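# Exceptions to uniform boundedness are sparse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faber proved that each of six graphs is the graph of rational preperiodic points of $z^2+c$ for infinitely many $c\in\mathbb Q$. We prove that these six graphs and the empty graph account for all but $X^{o(1)}$ of the parameters of height at most $X$. We also count each of the six with a power-saving error term. More generally, for rational maps of fixed degree over number fields of bounded degree, we prove uniform boundedness of preperiodic points and a Lang-type height bound outside $O(X^\varepsilon)$ conjugacy classes of height at most $X$. This implies Olechnowicz's Strong Zero-Density Conjecture with the optimal exponent. All results are unconditional.

## 1. Introduction

Let $f_c(z)=z^2+c$, and let $\operatorname{PrePer}(f_c,K)$ be the directed graph of its preperiodic points in a field $K$. For general rational maps we take preperiodic points in $\mathbb P^1(K)$. Write $H$ for the absolute multiplicative Weil height and $h=\log H$.

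### 1.1. Previous results

Faber [Fa] proved that each of the graphs
$$4(1,1),\quad 4(2),\quad 6(1,1),\quad 6(2),\quad 6(3),\quad 8(2,1,1)$$
is isomorphic to $\operatorname{PrePer}(f_c,\mathbb Q)$ for infinitely many $c\in\mathbb Q$. The labels give the number of vertices and the cycle lengths. He also showed that every other nonempty graph occurs only finitely often.

This does not control the other graphs collectively, because infinitely many might occur. That would be excluded by the Morton–Silverman uniform boundedness conjecture, which is open even for $z^2+c$ over $\mathbb Q$. The strongest related results known to me are the following.

* Olechnowicz [Ol] proved that, in any one-parameter family, the rational preperiodic points are the generic ones outside a set of parameters of density zero. For Faber's families this yields the main terms in Theorem 1(c) below, with no power saving. He conjectured a power saving in every family. He proved it for certain families, and pointed out that even $z^2+t^2$ was out of reach.
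* Siu [Si] counted the parameters with each given graph, assuming the Morton–Silverman conjecture. Doyle and Krumm [DK] determined the graphs that occur infinitely often over quadratic fields.
* Only $O(X^{3/2})$ rational $c$ of height at most $X$ have a nonempty graph (Walde–Russo and Sadek; see [Ol]). Olechnowicz proved
$$X\ll\sum_{H(c)\le X}\#\operatorname{PrePer}(f_c,\mathbb Q)\ll X^{3/2}\log\log X\,\log\log\log X.$$
Related averages for polynomials of every degree are studied in [LM] and [Av].
* Benedetto [Be2] proved a bound that gives $\#\operatorname{PrePer}(f_c,\mathbb Q)\ll 1+h(c)$. Looper [Lo] proved uniform boundedness for polynomials assuming the $abcd$ conjecture. R. Zhang [Zh] recently proved it unconditionally for $z^d+c$ over a fixed number field when $d\ge4$, and over many fields when $d=3$. His unconditional results do not cover $d=2$. For one-parameter families over function fields, see [DP] and [JX].

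### 1.2. New results

Attach to each of Faber's graphs $G$ the following rational function $\psi_G$, of degree $e_G$.

| $G$ | $\psi_G(t)$ | $e_G$ |
|---|---|---|
| $4(1,1)$ | $1/4-t^2$ | 2 |
| $4(2)$ | $-3/4-t^2$ | 2 |
| $6(1,1)$ | $-2(t^2+1)/(t^2-1)^2$ | 4 |
| $6(2)$ | $-(t^4+2t^3+2t^2-2t+1)/(t^2-1)^2$ | 4 |
| $8(2,1,1)$ | $-(t^4+t^2+1)/(4t^2)$ | 4 |
| $6(3)$ | $-(t^6+2t^5+4t^4+8t^3+9t^2+4t+1)/(4t^2(t+1)^2)$ | 6 |

**Theorem 1.** *Consider the parameters $c\in\mathbb Q$ with $H(c)\le X$, where $X$ is large.*

*(a) The number of $c$ for which $\operatorname{PrePer}(f_c,\mathbb Q)$ is neither empty nor one of the six graphs is at most*
$$\exp\left(\frac{C\log X}{(\log\log X)^{1/4}}\right)=X^{o(1)},$$
*where $C$ is an absolute constant. In particular, this bounds the number of $c$ with a rational cycle of length at least $4$, that is, the number of counterexamples to Poonen's conjecture.*

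*(b) If $G$ is one of the four listed graphs with six or eight vertices, the same bound holds for the number of $c$ whose graph strictly contains $G$.*

*(c) For each of the six graphs,*
$$\#\{c:\operatorname{PrePer}(f_c,\mathbb Q)\cong G\}=\kappa(\psi_G)X^{2/e_G}+O\big(X^{1/e_G}\log X\big),$$
*where $\kappa(\psi_G)>0$ is given in Lemma 5.1.*

Theorem 1 rests on an estimate that is uniform in the orbit length and in the field.

**Theorem 2.** *Let $D\ge1$.*

*(a) There is $C=C(D)$ such that, for all $n\ge1$ and $X\ge3$, at most*
$$C(\log X)^C X^{C/2^n}$$
*algebraic numbers $c$ with $H(c)\le X$ have the following property: $f_c$ has a preperiodic point $x$ with $[\mathbb Q(c,x):\mathbb Q]\le D$ whose orbit has at least $n$ elements.*

*(b) Fix any collection of number fields of degree at most $D$. Call a graph frequent if it occurs, over fields in the collection, for infinitely many $c$. For every $\varepsilon>0$, only $O(X^\varepsilon)$ parameters of height at most $X$ have a non-frequent graph over some field in the collection.*

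The bound in (a) is a power of $\log X$ as soon as $n\ge\log_2\log X$.

Sparsity also holds for all rational maps. For $f\in\overline{\mathbb Q}(z)$, let $H(f)$ be the projective height of its coefficients. Let $H[f]\le H(f)$ be the infimum of $H(g)$ over all $\overline{\mathbb Q}$-conjugates $g$ of $f$, and let $\hat h_f$ be the canonical height.

**Theorem 3.** *Given $d\ge2$, $D\ge1$ and $\varepsilon>0$, there are $m$ and $C$ such that the following holds for all $X\ge3$. Up to conjugacy over $\overline{\mathbb Q}$, there are at most $CX^\varepsilon$ pairs $(f,x)$ such that*

* *$f\in K(z)$ has degree $d$ and $x\in\mathbb P^1(K)$, for some $K$ with $[K:\mathbb Q]\le D$;*
* *$H[f]\le X$ and $\hat h_f(x)\le d^{-m}\log X$;*
* *the orbit of $x$, finite or infinite, has more than $m$ elements.*

*Consequently, outside at most $CX^\varepsilon$ conjugacy classes, every degree $d$ map $f\in K(z)$ with $[K:\mathbb Q]\le D$ and $H[f]\le X$ satisfies*
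$$\#\operatorname{PrePer}(f,K)\le N(d,m):=\sum_{0\le i<j\le m}(d^i+d^j),$$
*and $\hat h_f(x)>d^{-m}\log X$ for every non-preperiodic $x\in\mathbb P^1(K)$.*

The consequence follows because a point whose orbit has at most $m$ elements solves $f^i(x)=f^j(x)$ for some $i<j\le m$. There are at most $N(d,m)$ such points.

**Theorem 4.** *Let $K$ be a number field and let $f\in K(T)(z)$ have degree at least $2$. The specialization map*
$$\operatorname{PrePer}(f,K(T))\longrightarrow\operatorname{PrePer}(f_t,K)$$
*is a bijection for all but $O(X^{[K:\mathbb Q]})$ of the $\asymp X^{2[K:\mathbb Q]}$ parameters $t\in K$ with $H(t)\le X$.*

This proves the Strong Zero-Density Conjecture of [Ol], with the square-root saving that was deduced there from the Morton–Silverman conjecture. The family $z^2+t$ shows that the exponent is optimal.

These theorems do not prove the Morton–Silverman conjecture. The exceptional sets are shown to be small, not finite, and the integer $m$ in Theorem 3 depends on $\varepsilon$.

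### 1.3. Method

All iterates of a preperiodic point have small height. On the other hand, the graph of a high iterate over a subvariety of the space of pairs $(f,x)$ has large degree, unless $x$ is preperiodic along that whole subvariety. The determinant method is very efficient on varieties of large degree, so we can apply it repeatedly.

The determinant method is due to Bombieri and Pila [BP]. Section 3 adapts Heath-Brown's $p$-adic version [HB] to points of bounded degree, keeping polynomial dependence on the degree of the variety (compare [CCDN]). The idea of iterating the method when all subvarieties have large degree comes from Ellenberg, Lawrence and Venkatesh [ELV]; see also [BM]. They obtain large degree from étale covers. Here it comes from the dynamics, and the iterate is chosen separately for each subvariety.

## 2. Conventions and quoted results

Throughout, $X\ge3$ and $L=\log X$. A *variety* is a closed subvariety of affine space that is defined and irreducible over $\mathbb Q$. Its degree is the sum of the degrees of its geometric components.

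For $P\in\overline{\mathbb Q}^n$ put $H(P)=H(1:P)$. For a variety $V$ put
$$V(D,X)=\{P\in V(\overline{\mathbb Q}):[\mathbb Q(P):\mathbb Q]\le D,\ H(P)\le X\}.$$
The degree of a rational function on a curve is its number of poles, with multiplicity, on the smooth projective model, summed over geometric components.

We use Bézout's inequality and the fact that linear projection does not increase degree. We also use two elementary height inequalities. If $G$ is a nonzero integer polynomial and $\|G\|_1$ is the sum of the absolute values of its coefficients, then
$$h(G(P))\le\log\|G\|_1+(\deg G)\,h(P).\tag{2.1}$$
If $\alpha$ is a nonzero element of a number field $K$, then
$$\sum_{\mathfrak p}\max(0,\operatorname{ord}_{\mathfrak p}\alpha)\log N\mathfrak p\le[K:\mathbb Q]\,h(\alpha).\tag{2.2}$$

We quote the following results.

**(Q1)** (Baker [Ba]; Benedetto [Be1] for polynomials.) Let $k$ be the function field of an irreducible complex curve. Let $f\in k(z)$ have degree at least $2$, and suppose that $f$ is not conjugate over $\bar k$ to an element of $\mathbb C(z)$. Then every point of canonical height zero is preperiodic. In particular, $x\in\mathbb P^1(k)$ is preperiodic if the functions $f^i(x)$ have bounded degree.

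**(Q2)** (Bousch [Bo], Morton [Mo], Gao [Ga].) Put $x_j=f_c^j(x)\in\mathbb Z[c,x]$, a polynomial of total degree $2^j$. The dynatomic polynomials are
$$\Phi_{0,b}=\prod_{j\mid b}(x_j-x)^{\mu(b/j)},\qquad \Phi_{a,b}=\frac{\Phi_{0,b}(c,x_a)}{\Phi_{0,b}(c,x_{a-1})}\quad(a\ge1).$$
They lie in $\mathbb Z[c,x]$ and are irreducible over $\mathbb C$. The curve $\Phi_{0,b}=0$ has genus at least $2$ for $b\ge4$.

A point of exact tail length $a$ and eventual period $b$ is a zero of $\Phi_{a,b}$. Since $\sum_{j\mid b}\mu(b/j)2^j\ge2^{b-1}$, we have $\deg\Phi_{a,b}\ge2^{a+b-2}$.

**(Q3)** (Poonen [Po, Theorems 1–3]; see [Fa, §§3–4].) With finitely many exceptions $c\in\mathbb Q$, the following hold. If $f_c$ has no rational cycle of length at least $4$, its graph is empty or is one of the six graphs. For each of the six, $\operatorname{PrePer}(f_c,\mathbb Q)$ contains $G$ if and only if $c\in\psi_G(\mathbb P^1(\mathbb Q))$.

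**(Q4)** (Rémond [Re, Théorème 1.1].) Let $F\in\mathbb Z[u,v]$ have degree $\delta$ and coefficients bounded in absolute value by $M\ge3$. If $F$ has finitely many zeros in $\mathbb Q^2$, it has at most $\exp(5^{\delta^4}\log M\log\log M)$ of them.

**(Q5)** (Hilbert irreducibility [Se, Chapter 9, especially §9.7].) Let $K$ be a number field and let $\Psi$ be a nonzero binary form over $K[T]$. For all but $O(X^{[K:\mathbb Q]})$ of the $t\in K$ with $H(t)\le X$, every zero of $\Psi_t$ in $\mathbb P^1(K)$ is the specialization of a zero of $\Psi$ in $\mathbb P^1(K(T))$.

**(Q6)** (Call–Silverman [CS, Theorem 3.1].) For $g\in\overline{\mathbb Q}(z)$ of degree $d\ge2$, we have $|\hat h_g-h|\ll_d 1+\log H(g)$ on $\mathbb P^1(\overline{\mathbb Q})$.

## 3. Covering points of bounded degree

**Proposition 3.1.** *Given $n$ and $D$, there is $C$ with the following property. If $V\subset\mathbb A^n$ is a variety of dimension $k\ge1$ and degree $\delta$, then $V(D,X)$ is covered by the zero sets of at most*
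$$C(\delta L)^C X^{C\delta^{-1/k}}\tag{3.1}$$
*polynomials over $\mathbb Q$. Each has degree at most $D\delta$, and none vanishes identically on $V$.*

*Proof.* All constants depend only on $n$ and $D$.

We may assume that $\delta$ exceeds any fixed constant. Indeed, $\mathbb A^n(D,X)$ has $X^{O(1)}$ elements. Choose a coordinate that is transcendental over $\mathbb Q$ as a function on $V$. Each point is covered by the minimal polynomial of its value in that coordinate. This proves the proposition for bounded $\delta$.

In Steps 1–3 we assume that $n=k+1$. Then $V$ is defined by a primitive irreducible $F\in R=\mathbb Z[z_1,\dots,z_n]$ of degree $\delta$. Put $\Sigma=V(D,X)$.

*Step 1: the size of $F$.* If $\Sigma$ lies in the zero set of a rational polynomial of degree at most $\delta$ that is not a multiple of $F$, we are done. Suppose not. Since $\Sigma$ is Galois stable, $F$ then spans the space of polynomials over $\overline{\mathbb Q}$ of degree at most $\delta$ that vanish on $\Sigma$.

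Put $N=\binom{\delta+n}{n}$. The coefficient vector of $F$ is proportional to the vector of signed maximal minors of an $(N-1)\times N$ matrix. Each row of this matrix lists the monomials of degree at most $\delta$ at a point of $\Sigma$. The projective logarithmic height of the vector is therefore at most $N\delta L+\log N!$. As $F$ is primitive,
$$\log\|F\|_1\ll\delta^{n+1}L.\tag{3.2}$$

*Step 2: sorting the points.* The singular points of $V$ are covered by one nonzero partial derivative of $F$. Let $P\in\Sigma$ be nonsingular, put $K=\mathbb Q(P)$, and choose $j$ with $\alpha=\partial_jF(P)\ne0$.

Call a rational prime $p$ *bad* for $P$ if, at some prime $\mathfrak p\mid p$ of $K$, either $P$ is not integral or $\operatorname{ord}_{\mathfrak p}\alpha>0$. By (2.1), (2.2) and (3.2),
$$\sum_{p\text{ bad}}\log p\le D\big(h(P)+h(\alpha)\big)\ll\delta^{n+1}L.$$
Let $\gamma$ be a large constant and put
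$$Y=\gamma\,\delta^{n+1}L\,X^{\gamma\delta^{-1/k}}.$$
Since $\sum_{Y<p\le2Y}\log p\gg Y$, some prime $p\in(Y,2Y]$ is not bad for $P$.

Choose $\mathfrak p\mid p$. Attach to $P$ the kernel $\mathfrak m\subset R$ of evaluation at $P$ followed by reduction modulo $\mathfrak p$. It is a maximal ideal, and $q=\#R/\mathfrak m$ satisfies
$$Y<q\le N\mathfrak p\le(2Y)^D.$$
We have $F\in\mathfrak m$ and $\partial_jF\notin\mathfrak m$, so $F\notin\mathfrak m^2$.

The ring $R$ has at most $q^n$ maximal ideals with residue field of size $q$. Hence at most $(2Y)^{D(n+1)}$ ideals occur, which is a bound of the form (3.1). It now suffices to find, for each $\mathfrak m$, a nonzero integer polynomial of degree less than $\delta$ that vanishes at all points attached to $\mathfrak m$.

*Step 3: the auxiliary polynomial.* The local ring $R_{\mathfrak m}$ is regular of dimension $n+1$, and $F\in\mathfrak m\setminus\mathfrak m^2$. So the maximal ideal of $R_{\mathfrak m}/(F)$ has $n$ generators. Counting monomials in them gives
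$$\#R/(\mathfrak m^t+(F))\le q^{t^n}\qquad(t\ge1).\tag{3.3}$$

Let $M$ be the number of monomials in $n$ variables of degree less than $\delta$, so that $\delta^n/n!\le M\le\delta^n$. Put
$$W=(n+2)D\delta L,\qquad t=\lfloor W/\log q\rfloor+1.$$
We claim that
$$t^n\log q\le M\delta L.\tag{3.4}$$
The right side is at least $\delta^{n+1}L/n!$. The left side is at most $2^n\max\{\log q,\ W^n/(\log q)^k\}$. From $\log q\ge\gamma L\delta^{-1/k}$ we get
$$W^n/(\log q)^k\le((n+2)D)^n\gamma^{-k}\delta^{n+1}L.$$
This is small enough once $\gamma$ is large. With $\gamma$ now fixed, $\log q\le D\log(2Y)\ll\delta L$, which is small enough once $\delta$ is large. This proves (3.4).

There are more than $X^{\delta M}$ polynomials of degree less than $\delta$ with integer coefficients in $[0,X^\delta]$. By (3.3) and (3.4), two of them are congruent modulo $\mathfrak m^t+(F)$. Let $G\ne0$ be their difference.

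If $P$ is attached to $\mathfrak m$ through $\mathfrak p$, then $\operatorname{ord}_{\mathfrak p}G(P)\ge t$. Also, by (2.1),
$$h(G(P))\le\log M+2\delta L\le(n+2)\delta L.$$
If $G(P)\ne0$, then (2.2) gives $t\log q\le W$, contrary to the choice of $t$. So $G(P)=0$, which finishes the hypersurface case.

*Step 4: general $V$.* We use the fact that a nonzero polynomial of degree at most $s$ cannot vanish on all of $\{0,\dots,s\}^n$.

The part at infinity of the projective closure of $V$ has dimension $k-1$ and degree at most $\delta$. Cut it successively by linear forms $\ell_1,\dots,\ell_k$. At each stage there are at most $\delta$ geometric components, so we can choose a form with coefficients in $\{0,\dots,\delta\}$ that vanishes identically on none of them. The resulting forms have no common zero on the part at infinity. They therefore define a finite map $V\to\mathbb A^k$, and
$$[\mathbb Q(V):\mathbb Q(\ell_1,\dots,\ell_k)]=\delta.$$

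Next choose a linear form $\ell_0$, with coefficients in $\{0,\dots,\delta^2\}$, that takes distinct values under the $\delta$ embeddings of this extension into an algebraic closure. Then $(\ell_0,\dots,\ell_k)$ maps $V$ onto a hypersurface $V'\subset\mathbb A^{k+1}$ whose equation has degree $\delta$ in the first variable. Projection does not increase degree, so $\deg V'=\delta$.

The set $V(D,X)$ maps into $V'(D,n\delta^2X)$. Apply the hypersurface case to the latter set and pull the polynomials back to $\mathbb A^n$. The bound keeps the form (3.1), because $(n\delta^2)^{\delta^{-1/k}}\ll1$ and $\log(n\delta^2X)\ll\delta L$. ∎

**Corollary 3.2.** *Let $\Gamma\subset\mathbb A^{r+1}$ be a variety of dimension $k\ge1$ and degree $\delta$. The projection of $\Gamma(D,X)$ to the first $r$ coordinates is covered by at most $C(\delta L)^CX^{C\delta^{-1/k}}$ varieties of dimension less than $k$ and degree at most $D\delta^2$. Here $C=C(r,D)$.*

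*Proof.* Intersect $\Gamma$ with each hypersurface from Proposition 3.1, apply Bézout's inequality, and take the closures of the projections of the components. ∎

In the same way, a curve $V\subset\mathbb A^n$ of degree $\delta$ satisfies
$$\#V(D,X)\le C(\delta L)^CX^{C/\delta},\qquad C=C(n,D).\tag{3.5}$$

## 4. Proof of Theorem 2

In the proof of (a), constants depend only on $D$. Let $\Sigma\subset\mathbb A^2$ be the set of pairs $(c,x)$ in the statement.

A preperiodic point of $f_c$ has absolute value at most $\max(1,|c|_v)$ at each finite place $v$, and at most $2\max(1,|c|_v)$ at each infinite place. Larger points escape to infinity. Hence
$$H(c,x,x_j)\le2X\qquad\text{for all }(c,x)\in\Sigma\text{ and all }j\ge0.\tag{4.1}$$

**From the plane to curves.** Choose $j$ with $L^2\le2^j<2L^2$. The graph of $x_j$ is a surface in $\mathbb A^3$ of degree $\delta=2^j$, and $(2X)^{\delta^{-1/2}}\ll1$. By (4.1) and Corollary 3.2, $\Sigma$ is covered by $O(L^{O(1)})$ varieties of dimension at most one and degree $O(L^4)$.

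A zero-dimensional variety, or a curve on which $c$ takes finitely many values, contributes no more values of $c$ than its degree. Let $Z$ be any other curve in the cover that meets $\Sigma$. It suffices to prove
$$\#(Z\cap\Sigma)\ll L^{O(1)}X^{O(2^{-n})}.\tag{4.2}$$

Let $e_j$ be the degree of the function $x_j$ on $Z$, and let $Z_j\subset\mathbb A^3$ be its graph. Comparing polar divisors and using $x_{j+1}=x_j^2+c$, we obtain
$$e_0\le\deg Z,\qquad e_{j+1}\le2e_j+\deg Z,\qquad e_j\le\deg Z_j\le e_j+\deg Z.$$

**Case 1: the $e_j$ are unbounded.** Take the least $j$ with $e_j\ge L$. Then
$$L\le\deg Z_j\le2L+2\deg Z\ll L^4.$$
The size of $j$ does not matter, since (4.1) holds for every $j$. Applying (3.5) to $Z_j$ gives $\#(Z\cap\Sigma)\ll L^{O(1)}$.

**Case 2: the $e_j$ are bounded.** Work over the function field of a complex component of $Z$. The product of the multipliers at the two finite fixed points of $f_c$ is $4c$, which is nonconstant. So $f_c$ is not conjugate to a map with constant coefficients. By (Q1), $x$ is preperiodic over this function field, say with exact tail length $a$ and eventual period $b$.

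By (Q2), $Z$ is the curve $\Phi_{a,b}=0$. At every point of $Z$, the orbit of $x$ has at most $a+b$ elements. Since $Z$ meets $\Sigma$, we have $a+b\ge n$, and so
$$2^{n-2}\le\deg Z\ll L^4.$$
Applying (3.5) to $Z$ gives (4.2). This proves (a).

For (b), choose $n$ with $C/2^n<\varepsilon$. By (a), we may discard the parameters that have a preperiodic orbit of size at least $n$ over some field in the collection. The remaining graphs have at most $N(2,n)$ vertices, so there are finitely many of them. Each non-frequent one occurs for finitely many $c$, by definition. ∎

## 5. Proof of Theorem 1

**Part (a).** By (Q3), it suffices to count the $c$ with a rational cycle of length $b\ge4$. Let $n$ be the largest integer with $16^n\le\frac14\log L$. Then $2^n\gg(\log L)^{1/4}$. By Theorem 2(a), cycles with $b\ge n$ account for at most
$$\exp\big(O(L/(\log L)^{1/4})\big)$$
parameters.

Now let $4\le b<n$. By (Q2) and Faltings's theorem, $\Phi_{0,b}$ has finitely many rational zeros. It divides $x_b-x$, which has degree $2^b$. The recursion $\|x_{j+1}\|_1=\|x_j\|_1^2+1$ gives $\|x_b-x\|_1\le2^{2^b}$. By Gelfond's inequality for factors of polynomials, the coefficients of $\Phi_{0,b}$ are at most $\exp(O(2^n))$ in absolute value.

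By (Q4), for large $X$ the number of rational zeros of $\Phi_{0,b}$ is at most
$$\exp\big(O(5^{16^n}\,n2^n)\big)\le\exp\big(e^{2\cdot16^n}\big)\le\exp(L^{1/2}).$$
The sum over $b<n$ is negligible compared with the previous bound. This proves (a).

**Part (b).** None of these four graphs is strictly contained in one of the six. Indeed, $6(1,1)$ and $6(2)$ have points of tail length two, $6(3)$ has a $3$-cycle, and $8(2,1,1)$ has neither. So (b) follows from (a).

**Part (c).** We need a standard lattice-point count. Let $\psi\in\mathbb Q(t)$ have degree $e\ge2$, and write $\psi=A/B$ with coprime integral binary forms of degree $e$. Define:

* $\rho=|\operatorname{Res}(A,B)|$;
* $\Omega=\{u\in\mathbb R^2:|A(u)|\le1,\ |B(u)|\le1\}$;
* $\omega$, the average of $\gcd(A(u),B(u),\rho)^{2/e}$ over the primitive classes $u\in(\mathbb Z/\rho\mathbb Z)^2$;
* $g$, the number of $\sigma\in\operatorname{PGL}_2(\mathbb Q)$ with $\psi\circ\sigma=\psi$.

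**Lemma 5.1.** *The number of $c\in\psi(\mathbb P^1(\mathbb Q))$ with $H(c)\le X$ is*
$$\kappa(\psi)X^{2/e}+O(X^{1/e}\log X),\qquad \kappa(\psi)=\frac{\omega\operatorname{area}(\Omega)}{2g\,\zeta(2)}.$$

*Proof.* For primitive $u\in\mathbb Z^2$, the integer $w=\gcd(A(u),B(u))$ divides $\rho$, so it depends only on $u$ modulo $\rho$. The condition $H(\psi(u))\le X$ is equivalent to $u\in(wX)^{1/e}\Omega$.

The set $\Omega$ is compact and semialgebraic. Let $J$ be the number of primitive classes modulo $\rho$. By lattice-point counting and Möbius inversion, each such class contains
$$\frac{\operatorname{area}(\Omega)T^2}{\zeta(2)J}+O(T\log T)$$
primitive vectors of $T\Omega$ as $T\to\infty$. Sum over the classes and identify $u$ with $-u$. This gives $g\kappa(\psi)X^{2/e}+O(X^{1/e}\log X)$ points $t\in\mathbb P^1(\mathbb Q)$ with $H(\psi(t))\le X$. All of them have $H(t)\ll X^{1/e}$.

Any solution $s\in\mathbb Q(T)$ of $\psi(s)=\psi(T)$ has degree one, so there are exactly $g$ solutions. By (Q5), all but $O(X^{1/e})$ of our points $t$ lie in a fibre of $\psi$ with exactly $g$ rational points. Dividing by $g$ proves the lemma. ∎

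By (Q3), Lemma 5.1 counts, up to $O(1)$, the parameters whose graph contains $G$. If $G$ has six or eight vertices, part (b) shows that the containment is strict for only $X^{o(1)}$ of them. If $G$ has four vertices, the cases just proved and part (a) show that it is strict for $O(X^{1/2})$ of them. Both quantities fit within the stated error terms. ∎

**Remark.** Theorem 1 and Benedetto's bound [Be2] give
$$\sum_{H(c)\le X}\#\operatorname{PrePer}(f_c,\mathbb Q)=4\big(\kappa(\psi_{4(1,1)})+\kappa(\psi_{4(2)})\big)X+O(X^{1/2}\log X).$$
Olechnowicz [Ol] obtained this formula, with constant $4.607\ldots$, assuming that there are no rational cycles of length greater than three. This particular consequence may overlap with [Av], and I claim no priority for it.

## 6. Proof of Theorem 3

### 6.1. Coordinates on the space of pairs

Put $r=2d-1$. For $y=(y_3,\dots,y_{2d+1})\in\mathbb A^r$, set
$$x_0=\infty,\qquad x_1=0,\qquad x_2=1,\qquad x_i=y_i\quad(3\le i\le2d+1).$$
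For binary forms $A,B$ of degree $d$, consider the equations
$$A(x_i)=x_{i+1}B(x_i)\qquad(0\le i\le2d).$$
Forms are evaluated at $(1,0)$ when $i=0$ and at $(x_i,1)$ otherwise. These are $2d+1$ linear equations in $2d+2$ coefficients. The signed maximal minors give a solution $(A_y,B_y)$ with coefficients in $\mathbb Z[y]$.

Suppose that the $x_i$ are distinct and that $(A,B)$ is a solution with nonzero resultant. For any other solution $(A',B')$, the form $AB'-A'B$ has degree $2d$ and $2d+1$ zeros, so it vanishes. The solution space is therefore a line. The system then has full rank, and $(A_y,B_y)$ spans that line.

Where $\operatorname{Res}(A_y,B_y)\ne0$, put $f_y=A_y/B_y$ and $x_i(y)=f_y^i(\infty)$ for all $i\ge0$. This agrees with the notation above. For $m\ge2d+1$, let $U_m\subset\mathbb A^r$ be the open set where the resultant is nonzero and $x_0,\dots,x_m$ are distinct. The functions $x_3,\dots,x_m$ are regular on $U_m$ and defined over $\mathbb Q$.

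Let $(f,x)$ be a pair over $K$, with $\deg f=d$, whose orbit has more than $m$ elements. Moving $x,f(x),f^2(x)$ to $\infty,0,1$ shows that $(f,x)$ is conjugate to $(f_y,\infty)$ for a unique $y\in U_m(K)$.

### 6.2. Some iterate has large degree

**Lemma 6.1.** *For every integer $e\ge1$ there is $m\ge2d+1$ with the following property. On every irreducible complex curve $Z\subset\mathbb A^r$ that meets $U_m$, one of $x_3,\dots,x_m$ has degree greater than $e$.*

*Proof.* Let $\mathcal Z_m$ be the set of irreducible curves that meet $U_m$ and on which $x_3,\dots,x_m$ all have degree at most $e$. Then $\mathcal Z_{m+1}\subset\mathcal Z_m$. Suppose that every $\mathcal Z_m$ is nonempty.

The coordinates of $\mathbb A^r$ are among these functions, so each curve in $\mathcal Z_m$ has degree at most $re$. Irreducible curves of degree at most $re$ form a constructible subset of a finite union of Chow varieties. Within it, $\mathcal Z_m$ is defined by two conditions:

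* $Z\cap U_m$ is nonempty;
* for each $3\le i\le m$, either $x_i$ is constant on $Z\cap U_m$, or it takes no value at $e+1$ distinct points of $Z\cap U_m$.

By Chevalley's theorem, $\mathcal Z_m$ is constructible.

The closures of the $\mathcal Z_m$ stabilize. Fix an irreducible component of the stable closure. Every $\mathcal Z_m$ contains a dense open subset of this component. Over $\mathbb C$, countably many dense open subsets of an irreducible variety have a common point. So some curve $Z$ belongs to every $\mathcal Z_m$.

Over $\mathbb C(Z)$, the point $\infty$ has an infinite orbit under $f_y$, and the members of this orbit have bounded degree. By (Q1), there is a Möbius map $\sigma$, defined over a finite extension of $\mathbb C(Z)$, such that $g=\sigma f_y\sigma^{-1}$ lies in $\mathbb C(z)$.

On the corresponding cover of $Z$, the functions $\sigma(x_i)$ have bounded degree. But $\sigma(x_i)=g^i(\sigma(\infty))$ has degree $d^i\deg\sigma(\infty)$. Hence every $\sigma(x_i)$ is constant. In particular $\sigma(\infty)$, $\sigma(0)$ and $\sigma(1)$ are constant, so $\sigma\in\operatorname{PGL}_2(\mathbb C)$. Then every $x_i$, and so every coordinate, is constant on $Z$. This is impossible for a curve. ∎

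**Lemma 6.2.** *Let $e$ and $m$ be as in Lemma 6.1. Let $V\subset\mathbb A^r$ be a variety of dimension $k\ge1$ that meets $U_m$. For some $3\le i\le m$, the closure $V_i\subset\mathbb A^{r+1}$ of the graph of $x_i$ over $V\cap U_m$ satisfies*
$$e<\deg V_i\ll_{d,m}\deg V.$$

*Proof.* Iterating $(A_y,B_y)$ gives $x_i=a_i/b_i$, where $a_i,b_i\in\mathbb Z[y]$ and $b_i$ has no zero on $U_m$. The variety $V_i$ is a component of the intersection of $V\times\mathbb A^1$ with the hypersurface $b_i(y)w=a_i(y)$. Bézout's inequality gives the upper bound for every $i$.

For the lower bound, fix a complex point of $V\cap U_m$. Let $\Lambda$ be a general affine subspace of codimension $k-1$ through it. A component $Z$ of $V\cap\Lambda$ through this point is a curve. By Lemma 6.1, some $x_i$ has degree greater than $e$ on $Z$.

A general value $a\in\mathbb C$ is then taken by $x_i$ at more than $e$ points of $Z\cap U_m$ that lie on no other component of $V\cap\Lambda$. These give more than $e$ isolated points in the intersection of $V_i$ with the affine subspace $\Lambda\times\{a\}$. Thus $\deg V_i>e$. ∎

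### 6.3. Counting

**Proposition 6.3.** *Given $d$, $D$ and $\varepsilon>0$, there is $m$ such that the set*
$$S=\{y\in U_m(\overline{\mathbb Q}):[\mathbb Q(y):\mathbb Q]\le D,\ \ H(y,x_i(y))\le X\text{ for }3\le i\le m\}$$
*has $O_{d,D,\varepsilon}(X^\varepsilon)$ elements.*

*Proof.* Let $C=C(r,D)$ be the constant of Corollary 3.2. We adjoin only one iterate at a time, so the ambient dimension is always $r+1$ and $C$ does not depend on $m$. Choose $e$ with $Ce^{-1/r}\le\varepsilon/(2r)$, and then choose $m$ by Lemma 6.1.

Let $V$ be a variety of dimension $k\ge1$ and degree at most $\Delta$ that meets $S$. Choose $i$ by Lemma 6.2. The set $V\cap S$ lies in the projection of $V_i(D,X)$, and
$$C(\deg V_i)^{-1/k}\le\varepsilon/(2r).$$
By Corollary 3.2, $V\cap S$ is covered by $O(X^{\varepsilon/r})$ varieties of dimension less than $k$ and degree $O(1)$. These constants depend only on $d$, $D$, $\varepsilon$ and $\Delta$.

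Start with $V=\mathbb A^r$. In each round, discard the members of the current cover that miss $S$, and apply this step to every remaining member of positive dimension. After $r$ rounds, $S$ is covered by $O(X^\varepsilon)$ zero-dimensional varieties of bounded degree. ∎

To finish the proof of Theorem 3, let $m\ge2d+1$ be arbitrary for the moment. Let $(f,x)$ satisfy the three conditions of the theorem, and let $y\in U_m(K)$ be the corresponding point.

Choose a conjugate pair $(g,x')$ over $\overline{\mathbb Q}$ with $H(g)\le2X$. For $0\le i\le m$,
$$\hat h_g(g^i(x'))=d^i\hat h_f(x)\le L.$$
By (Q6), $h(g^i(x'))\ll_d L$. For $3\le i\le m$, the number $x_i(y)$ is a cross-ratio of $x'$, $g(x')$, $g^2(x')$ and $g^i(x')$. Hence $h(x_i(y))\ll_d L$. The coordinates of $y$ are among these numbers, so
$$H(y,x_i(y))\le X^\beta\qquad(3\le i\le m),$$
where $\beta\ge1$ depends only on $d$ and not on $m$.

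Now choose $m$ by Proposition 6.3 with exponent $\varepsilon/\beta$, and apply that proposition with height bound $X^\beta$. There are $O(X^\varepsilon)$ possible points $y$, and $y$ determines the conjugacy class of $(f,x)$. ∎

## 7. Proof of Theorem 4

Discard the finitely many $t$ for which $f_t$ is undefined or has smaller degree. We first show that there is $m$ with the following property:

$(*)$ Only $O(X)$ parameters $t\in K$ with $H(t)\le X$ admit a $K$-rational preperiodic point whose orbit has more than $m$ elements.

The map sending $t$ to the conjugacy class of $f_t$ is a morphism from a curve to the moduli space of rational maps. It either has fibres of bounded size or is constant.

In the first case, $H(t)\le X$ implies $H(f_t)\le X^\beta$ for some $\beta=\beta(f)\ge1$. Theorem 3 with $\varepsilon=1/\beta$ gives $(*)$.

In the second case, apply Theorem 3 with a single value of $X$ that exceeds the common value $H[f_t]$. Only finitely many conjugacy classes of preperiodic pairs with long orbit occur. Their orbit sizes are therefore bounded, and $(*)$ holds after enlarging $m$.

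By Schanuel's theorem, $K$ has $\asymp X^{2[K:\mathbb Q]}$ elements of height at most $X$. A point of $\operatorname{PrePer}(f,K(T))$ keeps its orbit size under all but finitely many specializations. So $(*)$ forces every such orbit to have at most $m$ elements. Thus $\operatorname{PrePer}(f,K(T))$ is finite, and specialization is injective on it for all but finitely many $t$.

For surjectivity, write $f^i=A_i/B_i$ with binary forms over $K[T]$, and put
$$\Psi=\prod_{0\le i<j\le m}(A_iB_j-A_jB_i).$$
This form is nonzero, and its zeros are preperiodic for $f$. Outside the set in $(*)$, every point of $\operatorname{PrePer}(f_t,K)$ is a zero of $\Psi_t$. By (Q5), after removing a further $O(X^{[K:\mathbb Q]})$ parameters, every such zero is the specialization of a zero of $\Psi$ in $\mathbb P^1(K(T))$. ∎
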